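\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\can}{\lambda_{\mathrm{can}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Morse's shadowing theorem for Reeb flows]{Morse's shadowing theorem for Reeb flows over hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an arbitrary contact form for the canonical contact structure on the unit cotangent bundle of a closed hyperbolic surface. We show that every geodesic of the hyperbolic plane is followed, within a uniform distance, by an orbit of the lifted Reeb flow. Consequently the Reeb flow has a compact invariant set which is semiconjugate to the whole geodesic flow. No convexity, minimality or nondegeneracy is assumed. Along the way, we prove a local energy bound for pseudoholomorphic annuli and a version of Handel's global shadowing which controls orbits near the boundary of a pseudo-Anosov piece.
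\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main result}

Let $\Sigma=\HH/\Gamma$ be a closed, oriented hyperbolic surface, and let $M=S^*\Sigma$ be its unit cotangent bundle with the canonical cooriented contact structure $\xi$. A contact form $\lambda$ for $\xi$ has a Reeb vector field $X_\lambda$, whose flow we denote by $\varphi^t$. These Reeb flows are, up to time change, the Hamiltonian flows on fiberwise star-shaped energy levels in $T^*\Sigma$. One of them is the hyperbolic geodesic flow $\varphi_0^t$. We lift all of them to $\wt M=S^*\HH$ and write $\pi:\wt M\to\HH$ for the projection. A path $c$ in $\HH$ is a \emph{$C$-quasigeodesic} if
\[
C^{-1}|t-t'|-C\le d(c(t),c(t'))\le C|t-t'|+C .
\]

In 1924 Morse \cite{morse} proved that, for any Riemannian metric on $\Sigma$, each hyperbolic geodesic is followed within a uniform distance by a geodesic of that metric. Gromov \cite{gromov} and Denvir and MacKay \cite{dm} formulated this as a semiconjugacy from an invariant set onto the hyperbolic geodesic flow. Boyland and Gol\'e \cite{bg} extended it to convex Lagrangians. These arguments rest on the fact that every piece of a minimizer is again a minimizer. For Reeb flows, the closest result we know is due to Bramham and de Pooter \cite{bdp}, who construct the shadowing map under the assumption that the flow is coarsely minimal.

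Without convexity, orbits minimize nothing. Floer theory still provides chords and periodic orbits in prescribed homotopy classes, and hence positive entropy \cite{ms,alves}. However, it bounds only the total length of an orbit. A long orbit may spend this length on a long detour, so that nothing survives in the limit along a prescribed infinite geodesic. Our main theorem says that the conclusion of Morse's theorem holds nevertheless.

\begin{theorem}\label{t:main}
Let $\lambda$ be any contact form for $(S^*\Sigma,\xi)$.
\begin{enumerate}
\item There is a constant $C$ so that, for every oriented geodesic $\ell\subset\HH$, some orbit of the lifted Reeb flow projects to a $C$-quasigeodesic which has the same endpoints as $\ell$ and lies within Hausdorff distance $C$ of $\ell$.
\item There are a compact $\varphi^t$-invariant set $\mathcal K\subset M$, a continuous surjection $h:\mathcal K\to S^*\Sigma$, and a continuous function $\theta:\mathcal K\times\R\to\R$, with each $\theta(x,\cdot)$ an increasing homeomorphism, so that
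\[
h(\varphi^t(x))=\varphi_0^{\theta(x,t)}(h(x)).
\]
\end{enumerate}
\end{theorem}

Thus the contact structure alone forces the entire orbit structure of the hyperbolic geodesic flow. For instance, every minimal set of the geodesic flow is the image of a minimal set of $\varphi^t$.

Our approach comes from the program of Hofer, Wysocki, and Zehnder \cite{hwz}, who use surfaces transverse to a Reeb flow to obtain symbolic dynamics. Fish and Siefring \cite{fs} developed the general theory of the stable finite energy foliations used there and carried them across connected sums, with a view to energy levels on which classical methods fail. Such foliations cannot be used for all forms on $S^*\Sigma$: their index-$2$ leaves have only odd asymptotic limits \cite[Section 4]{fs}, while every orbit of $\varphi_0^t$ is even. We use transverse fibrations of arbitrary genus instead. Birkhoff sections exist generically by \cite{cm,cdhr}, building on \cite{cdr}, and for all Reeb flows by a recent theorem of Cristofaro-Gardiner and Edtmair \cite{cge}. We need a section whose boundary orbits are all positively oriented. We therefore include a direct proof that one exists (Theorem \ref{t:positive}), without claiming priority for that statement.

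The proof has four steps. First, the positive section and the Nielsen--Thurston classification give a model flow with a finite Markov coding. Second, pseudoholomorphic annuli produce orbits of the model. Giving the lifts of the binding slowly varying positive weights turns the global energy bound into a local one, except where the geodesic winds many times around one of finitely many closed geodesics. Third, we remove this exception by repeating cycles in the Markov graph. Finally, we pass from the model back to $\varphi^t$. Handel's global shadowing \cite{handel} loses control near the boundary of a pseudo-Anosov piece, and we restore it by a planarity argument.

\begin{remark}
The map $h$ need not be injective and does not preserve time, already for Riemannian metrics. The constant $C$ depends on $\lambda$ and is not effective. We do not claim that the orbit following a closed geodesic is periodic.
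\end{remark}

\subsection{Outline of the paper}
Sections \ref{s:reeb} and \ref{s:curves} contain background on Reeb dynamics and pseudoholomorphic curves. The positive section is constructed in Section \ref{s:positive}. Section \ref{s:handel} proves the shadowing result for surface maps. The model contact forms are built in Section \ref{s:model}, with one computation left to Appendix \ref{a:details}. Section \ref{s:weights} proves the local bound, and Section \ref{s:proof} proves Theorem \ref{t:main}.

Throughout, $C$ and $c$ denote positive constants which may change from line to line. They never depend on the geodesic being shadowed.

\section{Background in Reeb dynamics}\label{s:reeb}

An \emph{orbit set} is a finite collection of periodic orbits with positive integer multiplicities. Its \emph{action} is the integral of the contact form over it. Since $\xi$ is a trivial bundle, the spectral invariants of embedded contact homology give the following; see \cite{hutchings,cghr}, and \cite{irie1} for degenerate forms.

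\begin{theorem}\label{t:ech}
There are numbers $c_k(\lambda)$, defined for $k\ge1$ and all contact forms $\lambda$ for $\xi$, and a sequence $d_k\to\infty$, so that:
\begin{enumerate}
\item $c_k(\lambda)$ is the action of a null-homologous orbit set;
\item $c_k(a\lambda)=ac_k(\lambda)$ for constants $a>0$, and $c_k(f\lambda)\ge c_k(\lambda)$ for functions $f\ge1$;
\item $c_k(\lambda)^2/d_k\to\int_M\lambda\wedge d\lambda$.
\end{enumerate}
\end{theorem}

These numbers are invariant under contact isotopies. By Gray's theorem they are therefore defined along any smooth, simply connected family of contact forms containing $\lambda$.

\begin{lemma}\label{l:variation}
Let $\lambda_t$, $t\in[0,t_0]$, be a smooth path of contact forms with $c_k(\lambda_0)>0$.
\begin{enumerate}
\item If $a\le\dot\lambda_t(X_{\lambda_t})\le a'$, then $e^{at}\le c_k(\lambda_t)/c_k(\lambda_0)\le e^{a't}$.
\item If $c_k(\lambda_{t_0})>e^{bt_0}c_k(\lambda_0)$, then for some $t$ the form $\lambda_t$ has a nonempty null-homologous orbit set $\alpha$, of action at most $\max_tc_k(\lambda_t)$, with $\int_\alpha\dot\lambda_t\ge b\int_\alpha\lambda_t$.
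\end{enumerate}
\end{lemma}

\begin{proof}
Gray's isotopy pulls $\lambda_t$ back to $f_t\lambda_0$, where $\partial_t\log f_t$ is the pullback of $\dot\lambda_t(X_{\lambda_t})$. This gives (1).

For (2) we argue as in \cite{irie2}. By Arzel\`a--Ascoli we may perturb the path, and so assume that $\lambda_t$ is nondegenerate for almost every $t$. At some such $t$ the Lipschitz function $c_k(\lambda_t)$ has a derivative larger than $bc_k(\lambda_t)$. The finitely many orbit sets of bounded action continue smoothly in $t$, and $c_k$ agrees with the action of one of them, $\alpha$, along a sequence tending to $t$. The derivative is then $\int_\alpha\dot\lambda_t$.
\end{proof}

For a link $L$ of periodic orbits, let $M_L$ be the compact manifold obtained by replacing each point of $L$ by its circle of normal directions. The field $X_\lambda$ extends smoothly to $M_L$, by the linearized flow on the boundary. The \emph{residue} $n_\delta$ of a closed $1$-form $\eta$ on $M_L$ at a component $\delta$ is its integral over the positive meridian. For smooth $1$-forms $\kappa$ on $M$, Stokes' theorem gives
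\begin{equation}\label{e:residue}
\int_M\eta\wedge d\kappa=\sum_\delta n_\delta\int_\delta\kappa .
\end{equation}
Any numbers $n_\delta$ with $\sum n_\delta[\delta]=0$ in $H_1(M;\R)$ occur as residues.

An invariant probability measure $m$ on $M$ lifts to an invariant probability measure $\hat m$ on $M_L$, and we put $I_\eta(m)=\int\eta(X_\lambda)\,d\hat m$. This does not depend on the lift, because the flow on each boundary torus has a single rotation number. Since a limit of lifts is a lift, $I_\eta$ is a continuous affine function of $m$.

\section{Background on pseudoholomorphic curves}\label{s:curves}

Let $g\in\Gamma$ be primitive, with axis $\ell$ and translation length $|g|$. We use Fermi coordinates $(s,u)$ about $\ell$, in which the metric is $du^2+\cosh^2\!u\,ds^2$ and $\can=p_s\,ds+p_u\,du$. For $K>0$ consider the Lagrangian
\[
\mathcal L=\{u=0,\ p_s=K\}\subset T^*(\HH/\langle g\rangle).
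\]
It lies in $\{|p|\ge K\}$, and $\can|_{\mathcal L}=K\,ds$.

\begin{lemma}\label{l:annulus}
Let $J$ be a tame almost complex structure on $T^*\Sigma$ which is invariant under fiber dilation outside a compact set. Then $T^*(\HH/\langle g\rangle)$ contains a $J$-holomorphic annulus in the class $g$ with one boundary circle on the zero section and the other on $\mathcal L$.
\end{lemma}

\begin{proof}
Consider maps of $[0,r]\times\R/\Z$, with $r$ variable, normalized so that $s=0$ at $(r,0)$. All have area $K|g|$. For the standard split structure in the coordinates $(s,p_s,u,p_u)$ there is exactly one solution, since the $(u,p_u)$-component has zero area and hence vanishes. This solution is regular.

Join $J$ to the split structure as follows. First pass through structures which are dilation invariant at infinity and adapted to the metrics $du^2+\cosh^2(\tau u)\,ds^2$, with $\tau$ going from $1$ to $0$. Then make the structure split outside a very large disk bundle, and deform it inside through translation-invariant structures.

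Along this path the geometry is uniformly bounded. By monotonicity, an annulus starting on the zero section stays in a fixed disk bundle and has bounded diameter. Since it meets $\mathcal L$, it stays in a compact set. There are no sphere or disk bubbles, by exactness and incompressibility of the Lagrangians. The modulus cannot tend to $\infty$ because $g\ne1$, nor to $0$ because the Lagrangians are disjoint. The usual mod $2$ cobordism argument, with domain-dependent perturbations, gives a solution for $J$.
\end{proof}

Now let $\lambda_a$, $a\in\R$, be a slowly varying path of contact forms isotopic to $\lambda$, constant for $a\ge0$ and equal to a form $\lambda_-$ for $a\ll0$. Gray's theorem identifies $(\R\times M,e^a\lambda_a)$ with the complement of the zero section in $T^*\Sigma$. On $\{a\ge0\}$ the identification is independent of the rest of the path and takes $\partial_a$ to the dilation field. Let $J$ be tame and $\R$-invariant on both ends. On the lower end assume that $J$ preserves $\ker\lambda_-$, is compatible there with $d\lambda_-$, and takes $\partial_a$ to a positive constant multiple of $X_{\lambda_-}$. Take $K$ so large that $\mathcal L\subset\{a\ge2\}$.

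\begin{lemma}\label{l:neck}
There is a sequence of compact $J$-holomorphic curves in $\R\times\wt M/\langle g\rangle$, lying above levels $a_\nu\to-\infty$, whose oriented boundary is a loop on $\mathcal L$ in the class $g$ minus a union $S_\nu$ of loops in $\{a=a_\nu\}$. The angle between $S_\nu$ and $X_{\lambda_-}$ tends uniformly to zero, and one component of $S_\nu$ converges to a periodic orbit of $\lambda_-$ in the class $g$.
\end{lemma}

\begin{proof}
Modify $J$ below level $-2\nu$ so that it extends over the zero section, and apply Lemma \ref{l:annulus}. On the cylindrical region, the integral of $\lambda_-$ over a level slice increases with $a$ and is bounded independently of $\nu$. So there are slabs of unit height in $\{-2\nu<a<-\nu\}$ on which the area is bounded and the integral of $d\lambda_-$ tends to zero.

Project these pieces to $\R\times M$ and translate them to a common slab. They have genus zero, so by target-local Gromov compactness \cite{fish} a subsequence converges on a smaller slab. The limit is tangent to the span of $\partial_a$ and $X_{\lambda_-}$. At a regular level which avoids the nodes, the slices converge smoothly to periodic orbits. Each slice is a union of disjoint circles in the annulus which is homologous to the core, so one of these circles represents $g$.
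\end{proof}

In particular we recover the known fact that $\lambda$ has a periodic orbit over every primitive conjugacy class of $\Gamma$.

\section{Birkhoff sections with positive boundary}\label{s:positive}

\begin{theorem}\label{t:positive}
There are a link $B$ of periodic orbits of $\lambda$ and a closed $1$-form $\eta$ on $M_B$, in a primitive integral class, which is positive on $X_\lambda$ and positive on the meridian circles of $\partial M_B$.
\end{theorem}

The proof combines the usual duality with invariant measures, as in \cite{ghys,cdhr}, with Irie's idea \cite{irie1,irie2} of varying the contact form in Theorem \ref{t:ech}. We vary it by adding the flux of an invariant measure, spread along negatively twisting helices. Write $X=X_\lambda$ and $\vol=\lambda\wedge d\lambda$.

\begin{proposition}\label{p:measure}
For every invariant probability measure $m$ there are a link $L$ of periodic orbits, possibly empty, and a closed $1$-form $\eta$ on $M_L$ with nonnegative residues and $I_\eta(m)>0$.
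\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:positive} from Proposition \ref{p:measure}]
The functions $I_\eta$, for $\eta$ with nonnegative residues, form a convex cone of continuous affine functions on the compact convex set of invariant probability measures. Suppose none is everywhere positive. Then Hahn--Banach gives a probability measure on this set whose barycenter contradicts the proposition. So some $I_\eta$ is positive.

Change $\eta$ by an exact form so that it has constant coefficients in tubular coordinates near $L$. It then extends over the components with residue zero, and we let $B$ consist of the others. Averaging $\eta$ along the flow for a long time makes it pointwise positive on $X$. It remains positive on the meridian circles, which the flow permutes. Finally, perturb the class to a rational one and rescale.
\end{proof}

For the rest of the section, suppose that $m$ violates Proposition \ref{p:measure}. Taking $L=\emptyset$ shows that $\int\beta(X)\,dm=0$ for every closed form $\beta$ on $M$.

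\subsection{A monotone smoothing}
Fix a unitary trivialization $\xi\cong M\times\C$ and a metric. For a small disk $D\subset\C$ about $0$ define $\Phi:M\times D\to M$ by $\Phi(x,v)=\exp_xv$. For a constant $\Omega$ consider the commuting vector fields
\[
Y=(X,-\Omega iv),\qquad V=(0,v)
\]
on $M\times D$. The fiber $\Phi^{-1}(y)$ is parametrized by $v\in D$. Let $Y_v,V_v\in T_yM$ be the images of $Y,V$ at its points, and put $\vartheta_v=\vol(Y_v,V_v,\cdot)$.

At $v=0$ we have $Y_v=X$ and $V_v=0$. The derivatives in $v$ there are $-\Omega i+O(1)$ and the identity, with $O(1)$ independent of $\Omega$. Choose $\Omega$ large and then $D$ small. Then $|\lambda(Y_v)-1|\le\frac14$ and
\begin{equation}\label{e:twist}
\vol(Y_{v'},\,V_v-V_{v'},\,Y_v-Y_{v'})\le0\qquad\text{for all }v,v'\in D .
\end{equation}

Near a periodic orbit $\delta$ we use coordinates $(t,v)\mapsto\Phi(\delta(t),v)$, with $\theta=\arg v$. The linearized flow satisfies an equation $\theta'=A(t,\theta)$, where $A$ and $\partial_\theta A$ are bounded independently of $\delta$. We may assume $A+\Omega\ge1$. Let $\varrho(\delta)>0$ be the time average of $A+\Omega$ along a solution.

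Fix a small $q>0$. The constants $C$ in this section are independent of $q$. Write $m=m_1+m_2$, where $m_1$ is the restriction of $m$ to finitely many periodic orbits and the flux of $m_2$ through every sufficiently small transverse disk is at most $q^2$. Let $\rho$ be a smooth, rotation-invariant probability measure supported inside $D$. Let $\rho_r$ be its image under $v\mapsto rv$, and put $\Pi(u)=\rho\{|v|\le u\}\le\min(1,Cu^2)$. For $r\in(0,1]$ the measure
\[
\mu_r=m_1\otimes\rho_r+m_2\otimes\rho_{qr}
\]
is $Y$-invariant. Disintegrate it over $(M,\vol)$ by $\Phi$, with fiber measures $\mu_{r,y}$ on $D$, and set $Z_r(y)=\int Y_v\,d\mu_{r,y}$.

The field $Z_r$ is smooth, because $m$ is smooth along orbits and $\Phi$ is a local diffeomorphism on the product of an orbit with $D$. For the same reason, the fiber measures $\sigma_{j,y}$ of $m_j\otimes(\text{Lebesgue})$ are comparable to the flux of $m_j$ through a transverse disk at $y$.

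By invariance of $\mu_r$, every $1$-form $\beta$ satisfies
\[
r\partial_r\int_M\beta(Z_r)\vol=\int d\beta(V_v,Y_v)\,d\mu_r
=-\int_M d\beta\wedge\int\vartheta_v\,d\mu_{r,y}.
\]
For closed $\beta$, letting $r\to0$ shows that $\int\beta(Z_r)\vol=0$. Hence $i_{Z_1}\vol$ has a primitive $\kappa_1$, and the solution of
\[
r\partial_r\kappa_r=-\int\vartheta_v\,d\mu_{r,y}
\]
satisfies $d\kappa_r=i_{Z_r}\vol$. With $q_1=1$ and $q_2=q$, integration gives, for $r\le s$,
\begin{equation}\label{e:kappa}
\kappa_r-\kappa_s=\frac1{2\pi}\sum_{j=1,2}\int
\Big[\Pi\Big(\frac{|v|}{q_jr}\Big)-\Pi\Big(\frac{|v|}{q_js}\Big)\Big]\frac{\vartheta_v}{|v|^2}\,d\sigma_{j,y}.
\end{equation}

Put $\lambda_{t,r}=\lambda+t\kappa_r$ for $t\ge0$. The kernel of $d\lambda_{t,r}$ is spanned by $X+tZ_r=\int Y_v\,d\nu$, where $\nu$ is $t\mu_{r,y}$ plus a unit mass at $v=0$. Let $\hat X=(X+tZ_r)/\nu(D)$. It is an average of vectors $Y_v$ with $|v|\le Cr$, so
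\[
|\hat X-X|\le Cr,\qquad|\vartheta_v(\hat X)|\le C|v|(|v|+r).
\]
Thus the integrands in \eqref{e:kappa}, evaluated on $\hat X$, are bounded by $C/q$. In particular $\kappa_r(\hat X)$ is bounded independently of $r$ and $t$. So there is a $t_0>0$ such that $\frac12\le\lambda_{t,r}(\hat X)\le\frac32$ for $t\le t_0$ and all $r$. These $\lambda_{t,r}$ are contact forms.

\begin{lemma}\label{l:monotone}
We have $c_k(\lambda_{t,r})\ge c_k(\lambda_{t,1})$.
\end{lemma}

\begin{proof}
Since $V_0=0$, symmetrizing in $v$ and $v'$ gives
\begin{align*}
-r\partial_r\lambda_{t,r}(X+tZ_r)&=\iint\vol(Y_v,V_v,Y_{v'})\,d\nu\,d\nu\\
&=-\frac12\iint\vol(Y_{v'},V_v-V_{v'},Y_v-Y_{v'})\,d\nu\,d\nu .
\end{align*}
This is nonnegative by \eqref{e:twist}. Apply Lemma \ref{l:variation}(1) as $r$ decreases.
\end{proof}

\subsection{Passing to the limit}
Let $b=(4\int\vol)^{-1}$. The volume of $\lambda_{t,1}$ has derivative $2\int\lambda(Z_1)\vol\ge1$ at $t=0$. After decreasing $t_0$, Theorem \ref{t:ech}(3) and Lemma \ref{l:monotone} give a single $k$ with
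\[
c_k(\lambda_{t_0,r})>e^{bt_0}c_k(\lambda)>0\qquad\text{for all }r.
\]
By Lemma \ref{l:variation}, for each $r$ some $\lambda_{t,r}$ has a nonempty null-homologous orbit set $\alpha_r$, whose total $\hat X$-period $T_r$ is bounded independently of $r$, with
\begin{equation}\label{e:gain}
\int_{\alpha_r}\kappa_r\ge\frac b2T_r .
\end{equation}
Along a sequence $r\to0$ these converge to a null-homologous orbit set $\alpha=\sum n_\delta\delta$ of $\lambda$, of action $T>0$. Let $L$ be its underlying link. Let $\eta$ have residues $n_\delta$ and constant coefficients in the coordinates $(t,\theta)$ near $L$. Put $E=\frac1{2\pi}\sum_\delta n_\delta\,m(\delta)\varrho(\delta)$.

\begin{lemma}\label{l:far}
As $s\to0$, $\int_\alpha\kappa_s\to I_\eta(m)-E$.
\end{lemma}

\begin{proof}
By \eqref{e:residue}, $\int_\alpha\kappa_s=\int\eta(Y_v)\,d\mu_s$. Now $|\eta(Y_v)|$ is at most a constant times $1+|v|/d(\Phi(x,v),L)$. The average of this bound over $\rho_s$ or $\rho_{qs}$ is bounded uniformly in $x$ and $s$. So dominated convergence applies to the part of $m$ off $L$. On a component $\delta\subset L$, the angle $\theta$ turns at rate $-\Omega$ along $Y$, whereas it turns at mean rate $\varrho(\delta)-\Omega$ in the definition of $I_\eta$. This accounts for $E$.
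\end{proof}

\begin{lemma}\label{l:near}
For all small $s$, $\ \limsup_{r\to0}\int_{\alpha_r}(\kappa_r-\kappa_s)\le E+CT/|\log q|$.
\end{lemma}

\begin{proof}
The term $j=2$ of \eqref{e:kappa} is supported in $|v|\le Cs$, so it contributes at most $(C/q)q^2T$.

For small $s$, the term $j=1$ is seen only by components of $\alpha_r$ converging to an orbit $\delta$ in the support of $m_1$. If $T_\delta$ is the period of $\delta$, this term equals
\[
\frac{m(\delta)}{2\pi T_\delta}\big[\Pi(|v|/r)-\Pi(|v|/s)\big](d\theta+\Omega\,dt)
\]
near $\delta$. There $\hat X$ is a convex combination of $X$, of $\partial_t-\Omega\partial_\theta$, and of vectors within $Cqr$ of $X$. Parametrizing the component by $t$, we obtain
\[
\big||v|'\big|\le C(|v|+qr),\qquad
-\frac{Cqr}{|v|}\le\theta'+\Omega\le A(t,\theta)+\Omega+\frac{Cqr}{|v|}+o(1)
\]
as $r\to0$. The contribution of $\Pi(|v|/s)$ tends to zero. It therefore suffices to bound the time average of $\Pi(|v|/r)(\theta'+\Omega)$ by $\varrho(\delta)+C/|\log q|$.

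Traverse the component many times and divide time into intervals of length $S=c|\log q|$, with $c$ small. By Gronwall's inequality, on each interval either $|v|\le Cq^{1/4}r$ throughout or $|v|\ge q^{1/2}r$ throughout. In the first case the integrand is at most $Cq^{1/2}$. In the second it is at most $\theta'+\Omega+Cq^{1/2}$, and $\theta'\le A(t,\theta)+Cq^{1/2}$.

Fix a solution $\theta_0$ of $\theta_0'=A(t,\theta_0)$. The increments of any two solutions differ by less than $2\pi$, and the error $Cq^{1/2}$ changes a solution by at most $1$ in time $S$. Since $\theta_0'+\Omega>0$, in both cases the integral over the interval is at most $\int(\theta_0'+\Omega)\,dt+C$. Summing over the intervals proves the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:measure}]
By \eqref{e:gain} and the last two lemmas,
\[
\tfrac b2T\le I_\eta(m)+CT/|\log q|\le CT/|\log q| .
\]
This is a contradiction if $q$ was chosen small enough.
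\end{proof}

\section{Global shadowing up to the boundary}\label{s:handel}

Fix $B$ and $\eta$ as in Theorem \ref{t:positive}. Using Section \ref{s:curves}, choose a link $A$ of further periodic orbits with two properties:
\begin{itemize}
\item their classes positively span $H_1(M;\R)=H_1(\Sigma;\R)$;
\item the tangent vectors of the corresponding oriented closed geodesics are $\frac1{10}$-dense in the unit tangent bundle.
\end{itemize}
Put $L=A\cup B$. The form $\eta$ defines a fibration $M_L\to\R/\Z$ with compact connected fiber $P$. Since $\pi_1(M_L)$ surjects onto $\Gamma$, we have $\chi(P)<0$. In this section we reparametrize the Reeb flow so that $\eta$ measures time, which changes speeds by a bounded factor. Let $f:P\to P$ be the return map.

By the Nielsen--Thurston classification \cite{flp}, $M_L$ is divided by tori transverse to the fibers into pieces of four kinds:
\begin{itemize}
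\item \emph{pseudo-Anosov pieces}, which are mapping tori of pseudo-Anosov maps with all singular points and punctures blown up to circles;
\item \emph{periodic pieces}, which are mapping tori of maps of finite order;
\item solid tori, filling in the interior singular orbits;
\item collars $T^2\times[0,1]$, lying between these pieces and along $\partial M_L$.
\end{itemize}
Let $\psi$ be a suspension flow for the fibration which preserves the pieces and is the given suspension on those of the first two kinds. Its return map $\Theta$ is isotopic to $f$. We call an orbit of $\psi$ \emph{regular} if it lies in the interior of a pseudo-Anosov piece.

\begin{theorem}\label{t:handel}
There are arbitrarily small neighborhoods $\mathcal V$ of the boundaries of the pseudo-Anosov pieces with the following property. For each $C_1$ there is a $C_2$ so that, whenever $y$ is a lift to $\wt M$ of a regular periodic orbit, $\pi y|_{[0,T]}$ is a $C_1$-quasigeodesic, and $y(0),y(T)$ lie over $P\setminus\mathcal V$, there is a lifted Reeb orbit $x$ for which $\pi x|_{[0,T]}$ is a $C_2$-quasigeodesic with endpoints within $C_2$ of those of $\pi y|_{[0,T]}$.
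\end{theorem}

\subsection{The estimates of Handel and Fathi}
This subsection adapts \cite{handel,fathi}; for reducible maps see also \cite{boyland}. Give $P$ a hyperbolic metric with geodesic boundary. Its universal cover $\wt P$ is quasi-isometric to a tree, and adding the ideal points gives a closed disk $\bar P$. Choose lifts $\tilde f$ and $\wt\Theta$ at bounded distance from each other.

Fix the pseudo-Anosov piece $N$ containing $y$, with stretch factor $\Lambda>1$. Its measured foliations define pseudometrics $D_u$ and $D_s$ on $\wt P$, which $\wt\Theta$ multiplies by $\Lambda$ and $\Lambda^{-1}$. Paths outside the preimage of the interior of $N$ have zero length for both. We call the noncompact components of this outside set \emph{blocks}. They are quasiconvex, and $\pr_Q$ denotes a nearest point projection to a block $Q$. Put $D=D_u+D_s$. We use three standard facts.
\begin{enumerate}
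\item[(T1)] The completed quotient of $(\wt P,D_u)$ is an $\R$-tree $\mathcal T$, in which unstable leaves embed isometrically. Distinct blocks are at $D$-distance at least $c$.
\item[(T2)] If $\pr_Qz$ and $\pr_Qz'$ are far apart, every path from $z$ to $z'$ passes within $C$ of $Q$.
\item[(T3)] A bound on $D(z,z')$ and on all the distances $d(\pr_Qz,\pr_Qz')$ gives a bound on $d(z,z')$.
\end{enumerate}
For (T3), note that the flat geodesic from $z$ to $z'$ has length at most $D(z,z')$. It therefore consists of boundedly many arcs, each of which is short or stays near a block. Each block occurs once, and distinct blocks have bounded projections to each other.

Write $[z]$ for the image of $z$ in $\mathcal T$. Summing a geometric series shows that
\[
\phi(z)=\lim_{k\to\infty}\wt\Theta^{-k}[\tilde f^kz]
\]
defines a continuous map $\phi:\wt P\to\mathcal T$, with $\phi\tilde f=\wt\Theta\phi$ and $D_u(\phi(z),[z])\le C$. It is equivariant under deck transformations.

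Let $y_k=\wt\Theta^ky_0$ represent $y$. For $z$ within bounded distance of $y_0$ put $z_k=\tilde f^kz$. Contraction gives $D_s(z_k,y_k)\le C$ for $k\ge0$. If $\phi(z)=[y_0]$, then also $D_u(z_k,y_k)\le C$.

\begin{lemma}\label{l:projection}
For each $\delta>0$ there is a constant so that, if $\pr_Qz_k$ and $\pr_Qy_k$ are farther apart than this constant, then $D_s(y_k,Q)<\delta$. If moreover $\phi(z)=[y_0]$, then also $D_u(y_k,Q)<\delta$.
\end{lemma}

\begin{proof}
Fix $j$. If the projections are far enough apart, then $k\ge j$, and at the times $k\pm j$ the projections to $\wt\Theta^{\pm j}Q$ are still far apart. By (T2) at time $k-j$ we get $D_s(y_k,Q)\le C\Lambda^{-j}$. When $\phi(z)=[y_0]$, (T2) at time $k+j$ gives $D_u(y_k,Q)\le C\Lambda^{-j}$. Now take $j$ large.
\end{proof}

By (T3), an orbit with $\phi(z)=[y_0]$ is close to $y$ whenever $y$ is away from the blocks. While $y$ lingers near a block, however, it may make a long excursion along that block. We must select an orbit which does not.

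\subsection{Orbits near a block}
Choose $m$ so that $\Theta^m$ fixes all prongs of $N\cap P$. Consider an unstable prong issuing from a block $Q$, with ideal endpoint $\zeta$. Up to deck transformations there are finitely many of these. Let $F$ be the lift of $f^m$ corresponding to the lift of $\Theta^m$ which fixes the prong.

The stable leaves crossing the prong cut off a neighborhood basis of $\zeta$. So the estimate for $\phi$ shows that $\zeta$ is an attracting fixed point of $F$ on $\bar P$. Its basin $W\subset\bar P$ is open, and contains every $z$ for which $\phi(z)$ lies in the same component of $\mathcal T\setminus[Q]$ as the prong.

Let $G$ be the group of deck transformations commuting with $F$. It is nontrivial, and it preserves $Q$, because $Q$ is the only block fixed by the corresponding lift of $\Theta^m$. We use the following facts from Nielsen theory \cite{ht,gjll}. The group $G$ is finitely generated and acts cocompactly on each set $\{z:d(Fz,z)\le R\}$. Every ideal fixed point of $F$ outside the limit set of $G$ is attracting or repelling on $\bar P$. The points $\beta\zeta$, $\beta\in G$, are distinct, so the basins $\beta W$ are disjoint.

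The next lemma is modeled on the triple boundary lemma of Koropecki, Le Calvez, and Tal \cite{klt}.

\begin{lemma}\label{l:k33}
Let $\Delta\subset\wt P$ be a closed disk with $F(\Delta)\cap\Delta=\emptyset$, and let $E_\beta$ be the component of $\beta W\setminus\Delta$ containing $\beta\zeta$. Then $F(E_\beta)\subset E_\beta$ for all but at most two $\beta\in G$.
\end{lemma}

\begin{proof}
Let $E'_\beta$ be the component of $\beta W\setminus(\Delta\cup F\Delta)$ containing $\beta\zeta$. Suppose that for three values of $\beta$ its closure in $\beta W$ meets both $\Delta$ and $F\Delta$. Embed $\bar P$ in the sphere and join the three points $\beta\zeta$ to an exterior point. Then three disjoint connected sets each join $\Delta$, $F\Delta$ and that point. This contradicts the nonplanarity of $K_{3,3}$.

For any other $\beta$ there are two cases. If the closure misses $\Delta$, then $F(E_\beta)=E'_\beta\subset E_\beta$. If it misses $F\Delta$, then $E_\beta=E'_\beta\subset F(E_\beta)$. In that case $E_\beta$ is backward invariant. As every orbit in $\beta W$ enters it, $E_\beta=\beta W$.
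\end{proof}

\begin{lemma}\label{l:dwell}
For each bounded set $\mathcal B\subset\wt P$ and $\ep>0$ there is a bounded set $\mathcal B'$ with the following property. Suppose that $z$ and $F^nz$ lie in $\mathcal B$, and that $z$ is joined to $\zeta$ by a path in $W$ whose projection to $Q$ lies in $\mathcal B$. Then each $F^jz$, $0\le j\le n$, either lies in $\mathcal B'$ or is moved less than $\ep$ by $F$.
\end{lemma}

\begin{proof}
Call the distance to the convex hull of the limit set of $G$ the \emph{depth}. Fix $R$. The points of depth at most $R$ which are moved at least $\ep$ are covered by the $G$-translates of finitely many disks $\Delta$ as in Lemma \ref{l:k33}. The given path can meet only those translates which belong to a finite list depending on $\mathcal B$. If it misses $\beta^{-1}\Delta$, then $\beta z\in E_\beta$. So, apart from two more values of $\beta$, the forward orbit of $z$ misses $\beta^{-1}\Delta$. This proves the claim for points of depth at most $R$.

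Points of sufficiently large depth $R_0$ are moved at least $\ep$. Since $F$ is a quasi-isometry coarsely preserving the hull, the first and last points of an excursion to depth at least $R_0$ have bounded depth. By the first paragraph they lie in a fixed compact set. It remains to bound the duration of such an excursion. It takes place behind a single boundary geodesic of the hull. The stabilizer of this geodesic acts cocompactly on the ideal points behind it, and there are finitely many such geodesics modulo $G$.

Suppose first that $F$ fixes none of these ideal points. Then some iterate of $F$ advances the projection to the geodesic by at least $1$, in a fixed direction, at all points of depth at least $R_0$, provided $R_0$ is large. This bounds the duration.

Otherwise, every ideal point behind the geodesic is a repeller or lies in the basin of an attractor. For large $R_0$, a point of depth at least $R_0$ then lies in such a basin or in a small repelling neighborhood. Hence a forward orbit in $\wt P$ which stays at that depth converges to an attractor. By compactness there is a uniform time within which an orbit starting in our compact set either ends its excursion or is trapped near an attractor. This again bounds the duration.
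\end{proof}

\subsection{Selecting the orbit}

\begin{proof}[Proof of Theorem \ref{t:handel}]
Fix a small $\delta$, and let $\mathcal V$ contain the points of $N\cap P$ whose lifts are within $D$-distance $\delta$ of a block. A \emph{visit} is a maximal interval of times $k$ during which $D(y_k,\wt\Theta^kQ)<\delta$ for some block $Q$. During a visit, $y_k$ lies in a sector between a stable and an unstable prong.

List the visits in $[0,T]$ which are longer than a large constant as $[k_j,k'_j]$, $j=1,2,\dots$. At time $k_j$ the $D_s$-distance to the block is at least $\delta/2\Lambda$. At time $k'_j$ the $D_u$-distance lies in $[\delta/2\Lambda,\delta]$.

Identify the image in $\mathcal T$ of the unstable leaf of $y_0$ with $\R$, with $[y_0]=0$. This leaf crosses the stable prong of the $j$-th visit, pulled back to time $0$. So the corresponding block is a point $b_j\in\R$, and $|b_j|$ is comparable to $\delta\Lambda^{-k'_j}$. In particular $1>|b_1|>|b_2|>\dots>0$.

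We choose nested arcs $\gamma_0\supset\gamma_1\supset\cdots$ in this leaf, using that the $\phi$-image of an arc contains the segment between the images of its endpoints. Let $\gamma_0$ be an arc within bounded distance of $y_0$ whose endpoints map to $\pm1$. If the leaf makes long runs along blocks, first shorten them as explained at the end of the proof. Given $\gamma_{j-1}$, start from the endpoint $e_j$ whose image lies on the opposite side of $0$ from $b_j$. Let $\gamma_j$ run from $e_j$ to the \emph{first} point at which $\phi=b_j$. Let $z$ be a point of the last arc with $\phi(z)=0$, and let $x$ be the Reeb orbit through $z$. By Lemma \ref{l:projection} and (T3), $d(z_k,y_k)\le C$ outside the long visits, and hence also at their ends.

Consider the $j$-th visit. On the subarc from $z$ to $e_j$ the map $\phi$ avoids $b_j$. So at any time $k$ of the visit, the image of this subarc lies in the basin $W$ of the unstable prong along which $y$ leaves. Also $|\phi(e_j)|\ge c\Lambda^{-k_j}$. Hence at a time $k=k_j+O(1)$ the image of $e_j$ lies in a small connected neighborhood of $\zeta$ contained in $W$. At this time $D_s(y_k,\wt\Theta^kQ)\ge c$. By Lemma \ref{l:projection}, the whole image of the subarc projects to the block within bounded distance of $y_k$. After a deck transformation, Lemma \ref{l:dwell} therefore applies to $z_k$, with $\mathcal B$ independent of $y$ and $j$. For the rest of the visit the points $F^iz_k$ stay within bounded distance of a $G$-orbit, and
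\begin{equation}\label{e:slow}
d(F^iz_k,F^{i'}z_k)\le\ep|i-i'|+C(\ep).
\end{equation}

The lift $F$ corresponds to an element of $\pi_1(M_L)$ commuting with $G$. Let $g$ be its image in $\Gamma$. During the visit, $\pi y(k+mi)$ stays near $g^i\pi y(k)$, while $\pi x(k+mi)$ is obtained by applying $g^i$ to the image in $\HH$ of $F^iz_k$. If $g=1$, the visit has bounded duration because $\pi y$ is a quasigeodesic. Otherwise $G$ maps into the cyclic centralizer of $g$, so $\pi x$ stays near the axis of $g$. For $\ep$ small compared with the systole of $\Sigma$, \eqref{e:slow} shows that $\pi x$ is a uniform quasigeodesic during the visit.

It follows that $\pi x|_{[0,T]}$ stays near the geodesic joining $\pi y(0)$ to $\pi y(T)$. Any time interval splits into at most two parts of visits and one interval at whose ends $x$ is close to $y$. On each part, the projection to this geodesic advances by at least $c$ times the duration, minus $C$. So $\pi x|_{[0,T]}$ is a uniform quasigeodesic.

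We finally explain the choice of $\gamma_0$. The argument uses only that $\gamma_0$ is a path within bounded distance of $y_0$ whose endpoints map to $\pm1$; it need not lie in the leaf. Take a leaf segment about $y_0$ of large fixed flat length. Its $\phi$-image contains $[-1,1]$. Each time it passes a block it crosses a single stable prong, so it runs only a bounded distance along the block. Replacing each such passage by a short arc, if necessary, and passing to a subpath gives $\gamma_0$.
\end{proof}

\section{The model contact forms}\label{s:model}

We now realize the regular orbits of $\psi$, up to any given period, as Reeb orbits. Related constructions appear in \cite{ch,zung}.

Choose thin disjoint closed solid tori $U_i$ around the components of $L$. Appendix \ref{a:details} provides a smooth $1$-form $\hat\eta$ on $M$, equal to $\eta$ outside the tori around $B$, with
\begin{equation}\label{e:etahat}
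\hat\eta(X_\lambda)>0,\qquad\lambda\wedge d\hat\eta\ge0,\qquad
\hat\eta\wedge d\hat\eta>0\ \text{ in the interiors of these tori}.
\end{equation}
Write $d\hat\eta=\sum_B\tau_i$, with $\tau_i$ supported in $U_i$. Around a component of $A$ choose coordinates $(t,r,\theta)$ with $\eta=dt$, and let $\tau_i$ be a nonzero, nonnegative radial bump function times $r\,dr\wedge d\theta$. On $\bigcup U_i$ there is a vector field $Z$, tangent to the boundary, with $\hat\eta(Z)>0$ and $\lambda(Z)\ge0$, so that every $\tau_i$ is a nonnegative multiple of $i_Z\vol$. By \eqref{e:etahat}, the forms $\lambda+k\hat\eta$ are contact for all $k\ge0$.

Identify $M\setminus\bigcup\operatorname{int}U_i$ with $M_L$, preserving the fibration. Fix Markov partitions for the pseudo-Anosov pieces. Abelian subgroups of $\Gamma$ are cyclic, so there is a finite set $\mathcal G$ of closed geodesics which accounts for the classes in $\Gamma$ of:
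\begin{itemize}
\item all loops in the $U_i$, in the collars and in the solid tori;
\item all orbits in the periodic pieces;
\item the finitely many periodic orbits meeting boundaries of Markov rectangles.
\end{itemize}
We call the lifts of these geodesics to $\HH$ \emph{exceptional lines}.

\begin{proposition}\label{p:model}
For each $T>0$ there is a contact form $\lambda^T$, joined to $\lambda+\hat\eta$ through contact forms positive on $Z$, with the following properties.
\begin{enumerate}
\item Its Reeb field $X^T$ is a positive multiple of $Z$ on $\bigcup U_i$, and $|X^T|\le C\hat\eta(X^T)$ with $C$ independent of $T$.
\item A periodic orbit of $\lambda^T$ with $\int\hat\eta\le T$, whose class in $\Gamma$ has a nonexceptional axis, is a regular orbit of $\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first build a closed $2$-form $\omega$ which is positive on the fibers. On the periodic and pseudo-Anosov pieces, start with the invariant area forms.

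Near a boundary torus of a pseudo-Anosov piece, use a flat radial coordinate $r$. By homogeneity the form is $d(r^2\sigma)$, where $\sigma$ is a $1$-form on the torus which is positive on the fiber circles. Let $\sigma_0$ be a closed form with the same property. Replace $\sigma$ by $\sigma_r=\sigma+\chi(r)(\sigma_0-\sigma)$, where $\chi=1$ near $0$, $\chi=0$ for $r\ge r_0$, and $|r\chi'|$ is small. The new form is
\[
r\,dr\wedge(2\sigma_r+r\partial_r\sigma_r)+r^2d\sigma_r ,
\]
with the last differential taken along the torus. It is positive on the fibers. Its kernel, normalized by $\eta=1$, is bounded and satisfies $|\dot r|\le Cr$, uniformly in $r_0$. Choose $r_0$ so small that an orbit meeting $\{r\le r_0\}$ remains near the torus for time $T$.

Near every dividing torus the form is now $dr\wedge\sigma'$, with $\sigma'$ closed on each torus $\{r=\mathrm{const}\}$. Multiplying by a positive function of $r$, we may assume that it extends to $r=0$ without vanishing. Forms of this type are closed, and positivity on the fibers is a convex condition. So we can interpolate across the collars and extend over the solid tori. On the $U_i$ around $A$ we take $r\,dr\wedge d\theta$. On those around $B$ we take $dt\wedge dr$ near the boundary, cut off within the shell where $Z=\partial_\theta$. The kernel of $\omega$ outside the pseudo-Anosov pieces can be chosen independently of $T$.

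The classes of $A$ positively span $H_1(M;\R)$. Adding nonnegative multiples of their forms $\tau_i$ therefore makes $\omega$ exact, say $\omega=d\beta$. Put $\lambda^T=\beta+k\hat\eta$. Wherever $\hat\eta\wedge d\hat\eta$ vanishes, $d\hat\eta=0$ and both $\hat\eta\wedge d\beta$ and $\hat\eta\wedge d\lambda$ are positive. Hence for large $k$ the segment from $\lambda+k\hat\eta$ to $\lambda^T$ consists of contact forms positive on $Z$. Properties (1) and (2) follow from the construction and the definition of $\mathcal G$.
\end{proof}

\section{A local energy bound}\label{s:weights}

A \emph{winding} of a geodesic or geodesic segment is a maximal subsegment lying within distance $1$ of a single exceptional line. Windings along distinct lines overlap in length at most $C$. Throughout this section $g\in\Gamma$ is primitive, and all windings of its axis $\ell$ have length at most $n$, where $n\ge1$. We regard the Fermi coordinate $s$ as a function on $\wt M$. Constants are independent of $g$ and $n$.

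\begin{proposition}\label{p:local}
There is a lift $y$ of a regular periodic orbit of $\psi$, translated forward by $g$, which spends time at most $Cn$ in $s^{-1}(I)$ for every interval $I$ of length $n$.
\end{proposition}

For $s_0\in\R$ and small $\ep>0$ put
\[
w=\exp\big(-\tfrac\ep n\sqrt{1+(s-s_0)^2}\,\big).
\]
The differential of $w\hat\eta$ has no sign on holomorphic curves. The next lemma corrects this.

\begin{lemma}\label{l:weight}
There is a $1$-form $\mu$ on $\wt M$ with $|\mu-w\hat\eta|\le C\ep w$ and $|d\mu|\le Cw$, so that $d\mu$ is a combination, with nonnegative constant coefficients, of the individual lifts of the forms $\tau_i$.
\end{lemma}

\begin{proof}
Let $\tau_j$ run over the individual lifts of the forms around $B$. Each is supported in a tube which projects within bounded distance of an exceptional line or of a point. On this tube $s$ varies by at most $n+C$, and by at most $Ce^{-d}$ if the tube lies at a large distance $d$ from $\ell$. Let $w_j$ be a value of $w$ on the tube. The closed form
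\[
E_0=\sum_jw_j\tau_j-d(w\hat\eta)=\sum_j(w_j-w)\tau_j-dw\wedge\hat\eta
\]
satisfies $|E_0|\le C\ep w$. We seek a primitive of the same size. The obstruction is the flux of $E_0$ through $\pi^{-1}(\ell)$.

For $k\in\Z$, the flux through $\pi^{-1}(\ell[k,k+1])$ is at most $C\ep w(k)$ in absolute value. By the choice of $A$, there are lifts of its components whose axes cross $\ell$ near $\ell(k)$, at an angle bounded below, in either direction. Choose one, with form $\tau'_k$, and a coefficient $0\le a_k\le C\ep w(k)$, so that the flux of $a_k\tau'_k$ through $\pi^{-1}(\ell)$ cancels this flux. Put $E=E_0+\sum a_k\tau'_k$. Then $|E|\le C\ep w$.

Integrating $E$ over the fibers of $\pi$ gives an exact $1$-form $d\chi$ on $\HH$. Normalize $\chi$ to vanish at the negative end of $\ell$. We claim that $|\chi|\le C\ep w$. On $\ell$ this follows from the cancellation just arranged.

Along the ray perpendicular to $\ell$ at $\ell(s)$, the function $w$ is constant. Each single lifted form has bounded flux over any path in $\HH$, since its fiber integral is bounded and supported near a line or a point. Boundedly many of the $\tau'_k$ meet the ray. A tube which meets the ray and lies at distance about $d$ from $\ell$ passes near the point of the ray at distance $d$. So there are boundedly many such tubes for each integer $d$, and they satisfy $|w_j-w(s)|\le C\ep e^{-d}w(s)$. Summing over $d$ proves the claim.

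Averaging over fiber rotations changes $E$ to an invariant form $\bar E$, by the differential of a form of size $C\ep w$. Let $\alpha$ be the connection form, normalized so that $\bar E-d(\chi\alpha)$ has zero fiber integral. This difference is the pullback of a form $E_1$ on $\HH$ with $|E_1|\le C\ep w$. Its primitive $\big(\int_0^uE_1(\partial_u,\partial_s)\,du\big)ds$ has norm at most $C\ep w\tanh|u|$. Altogether $E=de$ with $|e|\le C\ep w$, and we take $\mu=w\hat\eta+e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
Let $\lambda_a$ be a slow parametrization of the path in Proposition \ref{p:model}, equal to $\lambda+\hat\eta$ for $a\ge0$ and to $\lambda^T$ for $a\ll0$. We choose $T$ below. Choose vector fields $X_a$ with $\lambda_a(X_a)=1$ which are positive multiples of $Z$ on $\bigcup U_i$ and equal $X^T$ on the lower end. Let $J$ preserve $\ker\lambda_a$, compatibly with $d\lambda_a$, and take $\partial_a$ to a small positive multiple of $X_a$. If the path is slow enough, $J$ is tame and satisfies the assumptions of Lemma \ref{l:neck}. On $\{a\ge0\}$ we make all choices independently of $a$, $T$ and $g$.

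On $\R\times U_i$ the structure $J$ preserves the span of $\partial_a$ and $Z$. So every $\tau_i$ is nonnegative on $J$-complex lines, and hence so is $d\mu$.

Let $\bar w$ be the same function of $s$ as $w$, pulled back by $T^*\HH\to\HH$. On $\{a\ge0\}$ it is independent of $a$, comparable to $w$, and satisfies $|d\bar w|\le C\ep\bar w$. For small $\ep$ we therefore have
\[
d(\bar w\can)(v,Jv)\ge c\,\bar we^a|v|^2\qquad\text{on }\{a\ge0\}.
\]
Let $\chi_1(a)$ increase from $0$ to $1$ on $[0,1]$, and let $\chi_2(a)$ decrease from $1$ to $0$ on $[1,2]$. For a small fixed $c_0>0$, the form
\[
\chi_1\bar w\can+c_0\chi_2\mu
\]
has differential which is nonnegative on all $J$-complex lines. It equals $c_0\mu$ for $a\le0$, and it restricts to $Kw(s)\,ds$ on $\mathcal L$.

Apply Stokes' theorem to the full preimages in $\R\times\wt M$ of the curves of Lemma \ref{l:neck}. This is legitimate because they are $g$-periodic and $w$ decays exponentially. Writing $\wt S_\nu$ for the preimage of $S_\nu$, we get
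\[
\int_{\wt S_\nu}\mu\le C\int_\R w\,ds .
\]
By Proposition \ref{p:model}(1) and Lemma \ref{l:weight}, we can fix $\ep$ so that $\mu\ge\frac12w\hat\eta>0$ on vectors close in direction to $X^T$. We may thus discard all components but the one converging to a periodic orbit in the class $g$. The lift $y$ of this orbit does not depend on $s_0$, and for every $s_0$ it satisfies
\begin{equation}\label{e:local}
\int_yw\hat\eta\le C\int_\R w\,ds\le Cn .
\end{equation}

The same argument on the compact curves, with $w=1$ and $\mu=\hat\eta$, bounds $\int\hat\eta$ over one period by $C|g|$, with $C$ independent of $T$. Take $T=C|g|$. Then $y$ is a regular orbit of $\psi$ by Proposition \ref{p:model}(2). Since $\hat\eta$ measures time along $y$, \eqref{e:local} with $s_0\in I$ gives the result.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Consider the directed graph whose vertices are the lifts to $\wt M$ of the Markov rectangles and whose edges are the transitions of $\psi$. The group $\Gamma$ acts freely on it, and the quotient is a finite union of finite strongly connected graphs. We place the vertices in $\HH$ equivariantly, using $\pi$. Write $v\rightsquigarrow v'$ if there is a directed path from $v$ to $v'$.

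An \emph{$r$-chain} along a geodesic segment is a sequence $v_0\rightsquigarrow\dots\rightsquigarrow v_k$ of vertices within $r$ of the segment, with consecutive vertices at most $r$ apart, and with $v_0$ and $v_k$ within $r$ of the initial and final points. The finite-state arguments below are in the spirit of the theory of rational subsets of groups \cite{benois}.

\begin{lemma}\label{l:chain}
There is an $r$ so that every geodesic segment has an $r$-chain.
\end{lemma}

\begin{proof}
We first treat an axis $\ell$ whose windings have length at most $5n$. Let $y$ be given by Proposition \ref{p:local}, and let $b$ bound the speed of $\pi y$. For $j\in\Z$ let $t_j$ be the last integer time at which $s\le3bj$, and let $v_j$ be the vertex at that time. Then $v_j\rightsquigarrow v_{j+1}$. Let $t_j+m_j$ be the first later integer time at which $s\ge3bj+b$.

The intervals $[t_j,t_j+m_j]$ have disjoint interiors, and $|s-3bj|\le3b$ on the $j$-th of them. So any $n$ consecutive $m_j$ have sum at most $Cn$. A path whose projection to $\ell$ has length at least $b$ and whose own length is at most $bm_j$ lies within $Cm_j$ of $\ell$. Hence $d(v_j,\ell(3bj))\le Cm_j$, and the $v_j$ give $Cn$-chains along $\ell$.

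Suppose that a subsegment of $\ell$ of length $n$ runs near an exceptional line. Let $g_0$ generate the stabilizer of that line, translating in the direction of travel. At least half of the corresponding $v_j$ lie within a distance independent of $n$ from the points $\ell(3bj)$. Such vertices fall into boundedly many $\langle g_0\rangle$-orbits. By the pigeonhole principle there is a $p$, independent of $n$, so that for large $n$ two of them satisfy
\begin{equation}\label{e:cycle}
v_j\rightsquigarrow v_{j'}=g_0^{\,e}v_j,\qquad1\le e\le p .
\end{equation}

Now fix $n$ much larger than $p!$ times the length of any geodesic in $\mathcal G$, and take an arbitrary segment. From the middle of each winding longer than $4n$ remove a multiple of $p!$ periods, leaving a total length between $2n$ and $3n$. Close each gap by translating everything after it by the corresponding power of $g_0^{-1}$. The mismatches are of size $Ce^{-n}$ and are at least $n$ apart. So the result lies very close to a geodesic segment whose windings have length at most $4n+C$.

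By the specification property of the geodesic flow, this segment is followed closely by a closed geodesic whose remaining part has bounded length and passes near a fixed unit vector not tangent to $\mathcal G$. The windings of its axis have length at most $5n$. The first two paragraphs give a chain along the shortened segment. At each cut, \eqref{e:cycle} gives
\[
v_j\rightsquigarrow g_0^{\,e}v_j\rightsquigarrow g_0^{\,2e}v_j\rightsquigarrow\cdots .
\]
Since $e$ divides $p!$, we can use these vertices to reinsert the removed periods, translating the rest of the chain forward. This yields a chain along the original segment, with $r$ depending only on the fixed $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\ell$ be a geodesic, and take an $r$-chain along $\ell[-S,S]$. Since $\rightsquigarrow$ is transitive, we may pass to a subchain whose projection to $\ell$ advances by at least $1$ and at most $C$ at each step. Up to $\Gamma$ there are only finitely many pairs of vertices at bounded distance. So consecutive vertices of the subchain are joined by directed paths of bounded length, and the concatenation of these paths is a uniform quasigeodesic.

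By strong connectivity we can extend this path a bounded amount at both ends so that any orbit following it passes over $P\setminus\mathcal V$ near each end. Every finite directed path is followed by a lift of a regular periodic orbit. Theorem \ref{t:handel} now gives a Reeb orbit segment which projects to a uniform quasigeodesic with endpoints near $\ell(\pm S)$. By the Morse lemma it stays within $C$ of $\ell$ and passes within $C$ of $\ell(0)$. Shift time so that this happens at time $0$, and let $S\to\infty$. A limit orbit proves (1).

For (2) we use the classical construction, as in \cite{gromov,bg}. Let $\mathcal K$ be the set of points whose lifted orbits project to $C$-quasigeodesics, with $C$ from (1). It is compact and invariant. A lift $x$ of a point of $\mathcal K$ determines, continuously and equivariantly, the oriented geodesic $\ell_x$ with the same endpoints as its orbit. Let $\sigma_x(t)$ be the arclength coordinate of the projection of $\pi\varphi^t(x)$ to $\ell_x$. Choose $T$ so that $\sigma_x(t+T)-\sigma_x(t)\ge1$ for all $x$ and $t$. Let $h(x)$ be the unit covector along $\ell_x$ at the point with coordinate $T^{-1}\int_0^T\sigma_x(t)\,dt$.

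This map is continuous and descends to $\mathcal K$. Along an orbit the coordinate increases at a rate at least $1/T$, which gives the function $\theta$. By (1) every geodesic is some $\ell_x$, so $h$ is onto.
\end{proof}

\appendix
\section{Additional details for Section \ref{s:model}}\label{a:details}

We construct $\hat\eta$ near a component of $B$. Choose coordinates $(t,r,\theta)$ in which $\lambda$ is a positive multiple of $dt+r^2d\theta$. The functions $p=\eta(\partial_t)$ and $e=\eta(\partial_\theta)$ are bounded, and $e\ge c>0$ for small $r$ by Theorem \ref{t:positive}. Take small $r_1<r_2$ and smooth functions $h(r)$ and $\gamma(r)$ such that:
\begin{itemize}
\item $h$ is nondecreasing, vanishes near $0$, and equals $1$ exactly for $r\ge r_1$;
\item $\gamma$ is nonincreasing, constant near $0$, and at least $1+\max|p|$ on $[0,r_1]$;
\item $\gamma'<0$ on $[r_1,r_2)$, and $\gamma=0$ for $r\ge r_2$.
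\end{itemize}
Let $U_i=\{r\le r_2\}$ and
\[
\hat\eta=h\eta+(1-h)r^2d\theta+\gamma\,dt .
\]
Then $d\hat\eta=dr\wedge\big[h'(\eta-r^2d\theta)+2r(1-h)\,d\theta+\gamma'dt\big]$. The coefficients of $dt\wedge dr\wedge d\theta$ in $\hat\eta\wedge d\hat\eta$ and in $(dt+r^2d\theta)\wedge d\hat\eta$ are, respectively,
\begin{gather*}
h'\big[\gamma(e-r^2)-pr^2\big]+2r(1-h)(hp+\gamma)-\gamma'\big[he+(1-h)r^2\big],\\
h'(e-r^2-pr^2)+2r(1-h)-r^2\gamma' .
\end{gather*}
For small $r_2$ every term is nonnegative, and both $3$-forms are positive in the interior of $U_i$. Since $\eta(X_\lambda)$ and $dt(X_\lambda)$ are bounded below and $d\theta(X_\lambda)$ is bounded, also $\hat\eta(X_\lambda)>0$. This proves \eqref{e:etahat}. We let $Z$ span the kernel of $d\hat\eta$. For $r_1\le r<r_2$ we have $d\hat\eta=|\gamma'|\,dt\wedge dr$, so we may take $Z=\partial_\theta$ there and on $\partial U_i$.

\end{document}
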